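# Uniform bounded height in abelian schemes, and subgroups of the fibers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ge's bounded height theorem concerns a fixed subvariety of an abelian scheme, points outside its degeneracy locus, and subgroups that are flat over the base. We prove a version that is uniform in the subvariety, allows all subgroups that deform along it, and gives information on the degeneracy locus too. We then consider arbitrary subgroups of the fibers, and show that Ge's bounded height conjecture for them holds with at most $O(T^\epsilon)$ exceptions of height at most $T$. For powers of an elliptic scheme and for families over Shimura curves we prove that conjecture completely.

## 1. Introduction

Let $\pi:\mathcal A\to S$ be an abelian scheme of relative dimension $g$, where $S$ is normal and quasi-projective over a number field $K$. Fix a projective embedding of $\mathcal A$. It defines a total height $h$ on points, and a degree $\deg X$ and a height $h(X)$ on subvarieties. Fix also a fiberwise Néron–Tate height $\hat h$.

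For a subvariety $Y$, let $r(Y)$ be the relative dimension of its weakly special closure, and put $\delta_v(Y)=r(Y)-\dim Y$. Call $Y$ *$t$-anomalous* if $\dim Y>0$ and $\delta_v(Y)<t$. For $t\ge0$, Gao's degeneracy locus $X^{\deg}(t)$ is the union of the $t$-anomalous subvarieties of $X_{\mathbb C}$.

Let $\mathcal A_{\le t}$ be the union of the flat group subschemes of relative dimension at most $t$. The main theorem of Ge [Ge] bounds the height of the points of $X\setminus X^{\deg}(t)$ that lie in $\mathcal A_{\le t}$ or in a small height neighborhood of it. We strengthen it in three ways.

### 1.1. Scenario one: the subvariety moves

For an abelian subvariety $H$ of the fiber through $x$, put $\hat h_H(x)=\inf_{a\in H}\hat h(x-a)$.

**Definition 1.1.** Let $x\in X$. We say that $H\subseteq\mathcal A_{\pi(x)}$ *extends along $X$* if there are a finite surjection $X'\to X$ from a normal variety and an abelian subscheme of $\mathcal A\times_SX'$ whose fiber at some point above $x$ is $H$.

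This holds for subgroups that are flat over $S$. It also holds for every $H$ when $X$ lies in one fiber.

**Theorem A.** *For each $\Delta$ there is $c=c(\mathcal A,\Delta)$ with the following property. Let $X\subseteq\mathcal A$ have degree at most $\Delta$, let $x\in X\setminus X^{\deg}(t)$, and let $H\subseteq \mathcal A_{\pi(x)}$ have dimension at most $t$ and extend along $X$. Then*
$$h(x)\le c\,\bigl(1+h(X)+\hat h_H(x)\bigr).$$

For small $\epsilon$, a point $x$ in Ge's $\epsilon$-neighborhood of $\mathcal A_{\le t}$ satisfies $\hat h_H(x)\ll\epsilon(1+h(x))$ for some such $H$. So Theorem A contains Ge's theorem.

### 1.2. Scenario two: the subgroup is arbitrary

Let $\mathcal A_{(\le t)}$ be the union of all algebraic subgroups of dimension at most $t$ in all fibers. For fixed $X$ and $t$, set
$$\Sigma=\bigl(X\setminus X^{\deg}(t)\bigr)(\overline{\mathbb Q})\cap\mathcal A_{(\le t)}.$$

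**Conjecture 1.2** ([Ge, §9.3]). *The set $\Sigma$ has bounded height.*

**Theorem B.** *There is a constant $c$ such that:*

1. *Every $x\in\Sigma$ satisfies $h(x)\le c\max\{1,h_{\rm Fal}(\mathcal A_{\pi(x)})\}$.*
2. *For all $\epsilon>0$ and $T\ge1$, we have $\#\{x\in\Sigma: c<h(x)\le T\}\ll_\epsilon T^\epsilon$.*

The count in (2) includes points of all degrees over $\mathbb Q$. **Conjecture 1.2 is not proved here in general**; it is equivalent to replacing $T^\epsilon$ by a constant. In §7 we deduce it, for subvarieties of any dimension, on the union of the CM fibers and for several classes of abelian schemes.

### 1.3. Main result

Neither theorem says anything when $X^{\deg}(t)=X$. The main result has no nondegeneracy hypothesis.

**Theorem C.** *For all $\Delta$ and $\eta>0$ there is $c=c(\mathcal A,\Delta,\eta)$ with the following property. Let $X\subseteq\mathcal A$ have degree at most $\Delta$, let $x\in X$, and let $H\subseteq\mathcal A_{\pi(x)}$ have dimension at most $t$ and extend along $X$. If*
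$$h(x)>c\,\bigl(1+h(X)+\hat h_H(x)\bigr),$$
*then $x$ lies on a $t$-anomalous subvariety $Y\subseteq X$ with*
$$\deg Y\le c,\qquad h(Y)\le\eta\,h(x).$$

Theorem A follows by forgetting the bounds on $Y$. The constants are not effective.

### 1.4. Previous work

Ge's theorem extends Habegger's theorem for an abelian variety [H1]. Its case $t=0$ is closely related to the height inequality of [DGH]. For tori, Habegger [H2] gave bounds that are uniform in the subvariety.

Barroero, Capuano, Ge and Tropeano [BCGT] combined Ge's theorem with point counting to prove finiteness for flat subgroups of dimension less than $t$. For subgroups that are not flat, Ferrigno [Fe] treated curves meeting subgroups of CM fibers. A proof of the Zilber–Pink conjecture for mixed Shimura varieties has been announced by Alpöge, without a published argument (see [ZP]). Nothing here depends on it.

### 1.5. Outline of the strategy

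Passing to a real limit of homomorphisms is Habegger's idea. Combining it with Ax–Schanuel and with the Siu–Yuan inequality is Ge's. Both approximate the limit within one finite dimensional space of homomorphisms. Here the endomorphism algebra changes with $X$, so no such space is available. Two steps replace the approximation.

- In §3 we show that Betti volumes in a family are governed by one monodromy invariant polynomial. This lets us take limits of endomorphisms of different members.
- In §4 we bound the degree and height of the exceptional locus of the height inequality, independently of the denominator of the endomorphism. We use the product theorem, as in the Vojta–Faltings method.

Theorem C is proved in §5. For a fixed abelian variety, separation of height scales, limiting projectors and the product theorem also appear in [OAI]. Theorem B is proved in §6 by the counting method of [HP], [DR] and [BCGT]. Counting leaves a borderline case, which Theorem A settles.

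### Notations and conventions

1. Varieties are irreducible. Varieties and points are over $\overline{\mathbb Q}\subset\mathbb C$ unless stated otherwise. Dimensions of complex vector spaces are complex dimensions.
2. Heights, sums over places and arithmetic intersection numbers are absolutely normalized. The height of a subvariety is the Weil height of the Chow form of its closure. For a fixed morphism, the components of the fiber over $b$ have bounded degree and height $\ll1+h(b)$. This persists under fixed morphisms and under intersection with a fixed variety.
3. A *pointed family* over $Y$ is an abelian scheme with a level-3 structure, a symmetric rigidified relatively ample bundle $\mathcal L$, and a section $\sigma$. It has a modular map to a universal abelian variety $\mathfrak A_g$. If $Y$ is normal, all endomorphisms and abelian subvarieties of the geometric generic fiber extend over $Y$ [Ge, §2.3].
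4. For a pointed family, $r(Y)$ is the least dimension of an abelian subvariety of the geometric generic fiber modulo which a nonzero multiple of $\sigma$ is a constant point of the fixed part. For $Y\subseteq\mathcal A$ one uses the tautological section. Isogenies, torsion translations and dominant base changes do not affect $r$.

## 2. Bi-algebraic geometry of $\mathfrak A_g$

Let $\mathbf u:\mathbb R^{2g}\times\mathfrak H_g\to\mathfrak A_g$ be the uniformization. The point $(\beta,\tau)$ has complex coordinates $(z,\tau)$, where $z=\Pi_\tau\beta$, $\Pi_\tau=(D,\tau)$, and $D$ is the polarization type. Write $J_\tau$ for the resulting complex structure on $\mathbb R^{2g}$.

A *branch* of a complex subvariety $Z$ is an irreducible component of $\mathbf u^{-1}(Z)$. An *arc* is a nonconstant real analytic map on an open interval. We use three results of Gao.

**(F1)** [G1, Prop. 1.1], [G3, §5]. The smallest bi-algebraic set containing a branch of $Z$ has the form $(\beta_0+U)\times\mathcal T$. The subspace $U$ is rational, is stable under $J_\tau$ for all $\tau\in\mathcal T$, and has dimension $r(Z)$. We call $(U,\mathcal T)$ the *type* of the branch. The image of this set is the bi-algebraic closure $Z^{\rm biZar}$.

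**(F2)** Let $(\beta,\tau)$ be an arc, let $Z$ be the Zariski closure of its image, and let $(U,\mathcal T)$ be the type of a branch containing the arc. Then
$$\operatorname{trdeg}\mathbb C(z,\tau)+\dim Z\ge\dim U+\dim\mathcal T+1 .$$
This is the Ax–Schanuel theorem [G2, Thm. 1.1], applied to a component containing the arc of the intersection of $\mathbf u^{-1}(Z)$ with the Zariski closure of the arc.

**(F3)** [G2, Thm. 1.4], [G3, §5]. Call $Z\subseteq X$ *weakly optimal* if $\dim Z^{\rm biZar}-\dim Z$ strictly increases whenever $Z$ is enlarged in $X$. For each $X\subseteq\mathfrak A_g$ there are finitely many diagrams
$$\mathfrak A_g\xleftarrow{\ \iota_1\ }\mathcal A_1\xrightarrow{\ \varphi\ }\mathcal A_2$$
of Shimura morphisms such that, for each weakly optimal $Z$, the variety $Z^{\rm biZar}$ is the image of a component of a fiber of one of the maps $\varphi$. Here $\mathcal A_1,\mathcal A_2$ are abelian schemes defined over $\overline{\mathbb Q}$. Up to torsion translation both maps are fiberwise homomorphisms, $\iota_1$ is finite, and $\varphi$ is fiberwise surjective.

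**Lemma 2.1.** *In the situation of (F2), let $f(s)\in M_{2g}(\mathbb R)$ and $w(s)\in\mathbb R^{2g}$ be real analytic, with $fJ_\tau=J_\tau f$ and $f\beta=w$ along the arc. Put $k=\min_s\dim(U\cap\ker f(s))$.*

1. *If $f$ and $w$ are constant, then $\delta_v(Z)<k$.*
2. *If $\operatorname{trdeg}\mathbb C(f,w)\le1$, then $\delta_v(Z)\le k$. In case of equality, each $f(s)$ commutes with $J_{\tau'}$ for every $\tau'\in\mathcal T$.*

*Proof.* Commuting with $J_\tau$ is the algebraic condition $\Pi_\tau f=f_\tau\Pi_\tau$, where $f_\tau$ is the left block of $\Pi_\tau f$ multiplied on the right by $D^{-1}$. The vector $z$ satisfies
$$z\in\Pi_\tau(\beta_0+U\otimes\mathbb C),\qquad f_\tau z=\Pi_\tau w .$$
This linear system over $\mathbb C(\tau,f,w)$ has a solution space of dimension $k$. Hence (F2) gives
$$\delta_v(Z)\le k+\operatorname{trdeg}\mathbb C(\tau,f,w)-\dim\mathcal T-1 .$$
Both inequalities follow, because $\operatorname{trdeg}\mathbb C(\tau)\le\dim\mathcal T$. Equality in (2) forces the Zariski closure of $(\tau,f,w)$ to be the product of the closures of $\mathcal T$ and of $(f,w)$. The commutation condition then holds on this product. ∎

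## 3. Betti forms in families

### 3.1. Canonical metrics

A *gauge* on a closed subvariety of $\mathbb A^n$ is a family of functions $\lambda_v(z)=c\log^+|z|_v+c_v$. Here $c,c_v\ge0$, and $c_v$ depends only on the place of $\mathbb Q$ below $v$ and vanishes for almost all of these. Symmetric bundles carry their invariant adelic metrics [YZ, §6.1].

**Lemma 3.1.** *For a pointed family over an affine variety $Y$, put $L=\sigma^*\mathcal L$. There is a gauge $\lambda$ such that, for arbitrarily large $q$, some finite set of sections $\theta_j\in H^0(Y,qL)$ satisfies $\bigl|\log\max_j\|\theta_j\|_v\bigr|\le\lambda_v$ for all $v$.*

*Proof.* This is the Silverman–Tate estimate. Choose sections $s_j$ generating $3\mathcal L$. Both $([2]^*s_j)$ and $(s_j^4)$ generate $12\mathcal L$. By properness and the Nullstellensatz, the logarithm of the ratio of their maxima is bounded in absolute value by a gauge on $Y$. Tate's telescoping sum then bounds $|\log\max_j\|s_j\|_v|$ by a gauge on $Y$. Pull back by $2^l\sigma$ and take $q=3\cdot4^l$. ∎

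Consider a pointed family over $\mathcal Y$ and a morphism $p:\mathcal Y\to B$ with irreducible fibers $Y_b$ of dimension $d\ge1$. We call these data *prepared* if:

- $\mathcal Y$ and $B$ are smooth and affine, and $p$ is smooth and topologically locally trivial;
- $L$ has a nowhere vanishing section $\theta$;
- there is a finite morphism $(u,p):\mathcal Y\to\mathbb A^d\times B$.

This can always be arranged by shrinking first $\mathcal Y$ and then $B$. Assume it through §4.

The tuple $F_q=(\theta_j/\theta^q)_j$ of regular functions has no common zero, and
$$\Bigl|\log\|\theta\|_v+\tfrac1q\log|F_q|_v\Bigr|\le\lambda_v/q.\tag{3.1}$$
In particular $|\log\|\theta\|_v|$ is bounded by a gauge.

### 3.2. Betti volumes

Let $\mathbb V$ be the local system of real first homology groups, with polarization $\psi$ and complex structures $J_y$. The Betti coordinates $\beta$ of $\sigma$ have a well defined complex linear differential $d\beta$ with values in $\mathbb V$. A flat endomorphism $f$ of $\mathbb V$ defines a closed form
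$$\omega_f(v,v')=\psi\bigl(f\,d\beta(v),f\,d\beta(v')\bigr).$$
If $f$ commutes with $J$, this form is semipositive with kernel $\ker(f\,d\beta)$. If $f\in\operatorname{End}(\mathcal A/Y_b)_{\mathbb Q}$, it is the curvature of $\sigma^*f^*\overline{\mathcal L}$, and $\int_{Y_b}\omega_f^d$ is the geometric self-intersection number of that bundle [Ge, §6.4].

The algebras $\mathbb E_b=H^0(Y_b,\operatorname{End}\mathbb V)$ form a local system on $B$. By the theorem of the fixed part, the Hodge components of $f\in\mathbb E_b$ are flat on $Y_b$. So the operator norm $|f|$ for the Hodge metric is constant on $Y_b$. Also, $f$ commutes with $J$ on all of $Y_b$ if it does so at one point.

**Proposition 3.2.** *There is a flat family of polynomials $P$ on $\mathbb E$ with the following property. For each $\delta>0$ there is a dense open $B_\delta\subseteq B$, defined over $\overline{\mathbb Q}$, such that*
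$$\Bigl|\int_{Y_b}\omega_f^d-P(f)\Bigr|\le\delta|f|^{2d}\qquad(b\in B_\delta(\mathbb C),\ f\in\mathbb E_b).$$

*Proof.* Put $\rho=\frac12\log(1+\|y\|^2)+\frac12\log(1+\|p(y)\|^2)$ and $\phi=-\log\|\theta\|+c\rho$. For large $c$ we have $\rho-O(1)\le\phi\le2c\rho+O(1)$. The form $\Omega=dd^c\phi=\omega_1+c\,dd^c\rho$ is Kähler, and $|\omega_f|_\Omega\ll|f|^2$.

We use the comparison principle. If two plurisubharmonic exhaustions of an $n$-fold satisfy $\phi_1\le a\phi_2+O(1)$, then $\int(dd^c\phi_1)^n\le a^n\int(dd^c\phi_2)^n$. In particular $(\mathcal Y,\Omega)$ has finite volume.

Let $m(b)=\int_{Y_b}\Omega^d$. By (3.1), $\phi$ differs from $\phi_q=\frac1q\log\|F_q\|+c\rho$ by $O(\rho/q)+O(1)$. Their masses on $Y_b$ therefore agree up to a factor $1+O(1/q)$, uniformly in $b$. The mass of $\phi_q$ is a degree of the closure of the graph of $[F_q]$ on $Y_b$, so it is constant on a dense open subset of $B$. Thus there is a number $m_\infty$ such that, for each $\delta>0$, we have $|m(b)-m_\infty|\le\delta$ on a dense open set defined over $\overline{\mathbb Q}$.

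Next let $f$ be a flat section of $\mathbb E$ over a ball, and let $\alpha$ be a test form of degree $2\dim B-1$ on that ball. The form $\zeta=\omega_f^d\wedge p^*\alpha$ and its differential are bounded with respect to $\Omega$. With $n=\dim\mathcal Y$, Stokes' formula gives
$$\int_{\rho\le R}d\rho\wedge d^c\rho\wedge\Omega^{n-1}=\int_{\rho\le R}(R-\rho)\,dd^c\rho\wedge\Omega^{n-1}\ll R .$$
So the cutoffs $\chi_R=\chi(\rho/R)$ satisfy $\|d\chi_R\|_{L^2}\to0$. As the volume is finite, $\int d\zeta=-\lim\int d\chi_R\wedge\zeta=0$. Hence $b\mapsto\int_{Y_b}\omega_f^d$ is almost everywhere equal to a constant $P(f)$. These local polynomials glue.

Finally fix $b$, and let $b'\to b$ through points where the integral equals $P(f)$ and $m(b')=m_\infty$. Such points have full measure. Integrals against $\chi_R$ are continuous in $b'$, so
$$\Bigl|P(f)-\int_{Y_b}\chi_R\,\omega_f^d\Bigr|\ll|f|^{2d}\Bigl(m_\infty-\int_{Y_b}\chi_R\,\Omega^d\Bigr).$$
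Letting $R\to\infty$ proves the proposition. ∎

Fix $y_0\in\mathcal Y(\mathbb C)$ generic over $\overline{\mathbb Q}$, and let $Y_0$ be the fiber through it. Then $P(f)=\int_{Y_0}\omega_f^d$ on $\mathbb E_{p(y_0)}$.

**Lemma 3.3.** *For each $y\in\mathcal Y(\mathbb C)$ there is an isomorphism $\kappa_y:\mathbb V_y\to\mathbb V_{y_0}$ compatible with $\psi$, $J$, $\mathbb E$, $P$ and the action of $\operatorname{End}(\mathcal A/\mathcal Y)$.*

*Proof.* Parallel transport respects all these data except $J$, and so does the connected algebraic monodromy group $G$. The lifted period map has its image in a single $G(\mathbb R)^+$-orbit [Mo, §3]. So we can correct parallel transport by an element of $G(\mathbb R)^+$. ∎

## 4. The exceptional locus of the height inequality

We need the one-factor case of Faltings' product theorem [Fa, §3], [Ev], [Ré].

**(PT)** Given $d$ and $\epsilon>0$, there is $C$ with the following property. Let $Q\ne0$ be a polynomial in $d$ variables of degree at most $n$ and height at most $nM$, where $M\ge1$. If $Q$ vanishes to order at least $\epsilon n$ at $w$, then $w$ is a zero of a nonzero polynomial of degree at most $C$ and height at most $CM$.

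**Proposition 4.1.** *For a prepared family and $\nu>0$, there are $\alpha,c>0$ and a dense open $\mathcal Y^\circ\subseteq\mathcal Y$ with the following property. Let $y\in\mathcal Y^\circ$, $b=p(y)$ and $h_b=1+h(b)$. Suppose that $f\in\operatorname{End}(\mathcal A/Y_b)_{\mathbb Q}$ satisfies*
$$|f|<1,\qquad\int_{Y_b}\omega_f^d\ge\nu,\qquad\hat h(f\sigma(y))<\alpha h(y)-c\,h_b .$$
*Then $u(y)$ is a zero of a nonzero polynomial of degree at most $c$ and height at most $c\,h_b$.*

*Proof.* The constants $c_1,c_2,\dots$ and $c_v$ below are independent of $y$ and $f$. Put $\epsilon_v=1$ at archimedean places and $\epsilon_v=0$ elsewhere.

*Step 1: a small section.* On $Y_b$ put $\bar N=\sigma^*f^*\overline{\mathcal L}$ and $\bar N'=\bar L-\bar N$. The bundle $\mathcal L-f^*\mathcal L$ is relatively ample because $|f|<1$. So $\bar N$ and $\bar N'$ are both nef [YZ, §6.1].

Let $\bar M$ be $\mathcal O(1)$ with the metrics that define $h$. By (3.1), $\theta^{-1}$ is an effective section of $\bar M_1-\bar L$, where $\bar M_1$ is a fixed multiple of $\bar M$ twisted by constants. Writing tildes for the geometric bundles, we obtain on $Y_b$
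$$[\bar N^d\bar M]\le[\bar L^d\bar M]\le[\bar M_1^d\bar M]\le c_1h_b,\qquad[\tilde N^{d-1}\tilde M]\le c_1 .$$

Let $\bar N_b$ be $\bar N$ with its archimedean norms multiplied by $e^{-h_b}$. Then
$$[\bar N_b^{d+1}]\ge(d+1)\nu h_b,\qquad[\bar N_b^d\bar M]\le(d+1)c_1h_b.$$
Fix a rational $\alpha>0$ with $3\alpha(d+1)c_1<\nu$. The Siu–Yuan inequality [YZ, Thm. 5.2.2] bounds the volume of $\bar N_b-3\alpha\bar M$ below by $[\bar N_b^{d+1}]-3\alpha(d+1)[\bar N_b^d\bar M]>0$. So for some sufficiently divisible $k$ there is a nonzero $\xi\in H^0(Y_b,kN)$ with
$$\log\|\xi(z)\|_v\le k\bigl(\epsilon_vh_b-3\alpha\log^+|z|_v\bigr)\quad\text{for all }v,z.\tag{4.1}$$

*Step 2: the order of vanishing.* Fix $q$ in (3.1) so large that the coefficient of $\log^+|z|_v$ in $2\lambda_v/q$ is at most $\alpha$. Let $\mathcal Y^\circ$ be a dense affine open set on which $(u,p)$ is étale.

Eisenstein's estimate, that is, the quantitative implicit function theorem, gives a gauge $\mu$ on $\mathcal Y^\circ$ such that $u$ identifies a neighborhood $D_v$ of $y$ in $Y_b(\mathbb C_v)$ with a polydisc of radius $e^{-\mu_v(y)}$. After enlarging $\mu$, the functions $\log^+|z|_v$ and $\log|F_q(z)|_v$ differ on $D_v$ from their values at $y$ by at most $\epsilon_v$. Then (3.1) gives
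$$\bigl|\log\|\theta(z)\|_v-\log\|\theta(y)\|_v\bigr|\le\alpha\log^+|y|_v+c_v\qquad(z\in D_v).\tag{4.2}$$

Let $m=\operatorname{ord}_y\xi$. Let $\xi_m\in(kN)_y$ be the lexicographically first nonzero Taylor coefficient of order $m$ in the coordinates $u$. Apply Lemma 3.1 to $kN'$ on $Y_b$. It gives a gauge $\lambda'$ and sections of $jkN'$ for arbitrarily large $j$. The gauge $\lambda'$ depends on $b,f,k$, but not on $j$.

Given $v$, let $\xi'$ be the one among these sections with largest norm at $y$, and put
$$\Xi=\xi^j\xi'/\theta^{jk}\in\mathcal O(Y_b).$$
This function has order $jm$ at $y$, and its first Taylor coefficient is $\xi_m^j\xi'(y)/\theta(y)^{jk}$. Apply Cauchy's inequality on $D_v$, using (4.1) and (4.2). Divide by $j$ and let $j\to\infty$, so that $\lambda'$ disappears. After enlarging the $c_v$ we get
$$\log\|\xi_m\|_v\le m\mu_v(y)+k\bigl(\epsilon_vh_b-2\alpha\log^+|y|_v+c_v\bigr).$$
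Summing over $v$ gives
$$k\,\hat h(f\sigma(y))=-\sum_v\log\|\xi_m\|_v\ge k\bigl(2\alpha h(y)-c_2h_b\bigr)-c_3m\,(1+h(y)).$$
If $c\ge c_2+\alpha$, the hypothesis on $\hat h(f\sigma(y))$ forces $m\ge\alpha k/c_3$.

*Step 3: the product theorem.* Take one of the functions $\Xi$, with $j$ so large that the coefficient of $\log^+|z|_v$ in $\lambda'/jk$ and the sum of its constant terms are at most $1$. By (3.1) and (4.1),
$$\log|\Xi(z)|_v\le jk\,(c_4\log^+|z|_v+\gamma_v)\quad\text{for all }v,z,\qquad\sum_v\gamma_v\le c_4h_b .$$

Let $Q\ne0$ be the norm of $\Xi$ under the finite map $u:Y_b\to\mathbb A^d$. The coordinates of $\mathcal Y$ are integral over $\mathcal O(B)[u]$. Hence $Q$ satisfies an estimate of the same shape on $\mathbb A^d$, with a larger constant. By Cauchy's inequality, $\deg Q\le c_5jk$ and $h(Q)\le c_5jk\,h_b$.

Since $\Xi$ divides $Q\circ u$ and $u$ is étale at $y$, the order of $Q$ at $u(y)$ is at least $jm\ge\alpha jk/c_3$. Now apply (PT) and enlarge $c$. ∎

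## 5. Proof of the main theorem

### 5.1. The field of small heights

Fix real numbers $T_i\to\infty$ and a nonprincipal ultrafilter on $\mathbb N$. Limits, the symbols $o$ and $O$, and the words "almost all" refer to this ultrafilter. In the ultrapower of $\overline{\mathbb Q}$ consider
$$K_0=\{(a_i):h(a_i)=o(T_i)\}\ \subseteq\ K_1=\{(a_i):h(a_i)=O(T_i)\}.$$
The usual estimates for sums, products and roots show that these are algebraically closed fields containing $\overline{\mathbb Q}$.

A variety $Y$ over $K_0$ spreads out to a morphism $\mathcal Y\to B$, where $\mathcal O(B)\subset K_0$ is a finitely generated $\overline{\mathbb Q}$-algebra. The inclusion is a sequence of points $b_i\in B$ with $h(b_i)=o(T_i)$. Every dense open subset of $B$ contains almost all $b_i$. Put $Y_i=Y_{b_i}$.

By passing to Chow forms, one sees that a sequence of subvarieties of $\mathbb P^n$ arises in this way exactly when it has bounded degree and height $o(T_i)$.

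### 5.2. The rank of the height pairing

Consider a pointed family over a smooth $K_0$-variety $Y$, and a point $y=(y_i)\in Y(K_1)$ that is generic over $K_0$. Let $E_i=\operatorname{End}(\mathcal A/Y_i)_{\mathbb R}$, with Rosati involution $\dagger$ and with the trace taken on homology.

The trace form is nondegenerate, and $\dagger$ is the adjoint for the height pairing. So there is a unique $\Gamma_i=\Gamma_i^\dagger\in E_i$ with $\langle a\sigma(y_i),\sigma(y_i)\rangle=T_i\operatorname{tr}(a\Gamma_i)$ for all $a\in E_i$. Thus
$$\hat h(f\sigma(y_i))=T_i\operatorname{tr}(f\Gamma_if^\dagger).\tag{5.1}$$
The $\Gamma_i$ are positive semidefinite, and their traces are bounded. Let $\varrho$ be the number of eigenvalues of $\Gamma_i$ on the Lie algebra that have a nonzero limit, counted with multiplicity.

**Theorem 5.1.** *If $d=\dim Y\ge1$, then $r(Y_i)<d+\varrho$ for almost all $i$.*

*Proof.* We use induction on $d$. Shrinking $Y$ changes nothing, so we may spread it out to a prepared family. With the notation of Lemma 3.3, put
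$$\Gamma=\lim\kappa_{y_i}\Gamma_i\kappa_{y_i}^{-1}.$$
This is a flat, complex linear, positive semidefinite endomorphism of $\mathbb V$ on $Y_0$. Its image $W$ has dimension $\varrho$.

*The limit is degenerate.* Choose a real polynomial $\chi$ with $\chi(0)=\frac12$ that vanishes at the nonzero eigenvalues of $\Gamma$. Then $f=\chi(\Gamma)$ has kernel $W$. Choose $f_i\in\operatorname{End}(\mathcal A/Y_i)_{\mathbb Q}$ with $|f_i-\chi(\Gamma_i)|\to0$. Almost all $f_i$ have norm less than $1$. By (5.1) and Proposition 3.2,
$$\hat h(f_i\sigma(y_i))=o(T_i),\qquad\int_{Y_i}\omega_{f_i}^d\longrightarrow\int_{Y_0}\omega_f^d .$$

Since $y\notin Y(K_0)$, we have $\lim h(y_i)/T_i>0$. If the last integral were positive, Proposition 4.1 would apply for almost all $i$. It would give an algebraic relation over $K_0$ among the $d$ coordinates of $u(y)$, contradicting the genericity of $y$. So $\omega_f^d=0$ on $Y_0$, and $f\,d\beta$ has a nonzero kernel at every point of $Y_0$.

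Choose $y_1\in Y_0$ that is generic in $\mathcal Y$ over $\overline{\mathbb Q}$ and at which $f\,d\beta$ has maximal rank. By the constant rank theorem, $f\beta$ is constant on an arc through $y_1$. Let $Z\subseteq Y_0$ be the Zariski closure of this arc. Let $U\subseteq\mathbb V_{y_1}$ be the subspace that (F1) attaches to its modular image. Lemma 2.1(1) gives
$$\dim U-\dim Z<\dim(U\cap W).\tag{5.2}$$
If the modular image is a point, then $U=0$ and (5.2) is trivially true.

*Passing to a quotient.* As $y_1$ is generic, $U$ is the homology of an abelian subscheme $\mathcal B$ over $\mathcal Y$. Let $\mathcal A'\subseteq\mathcal B^\perp$ be the smallest abelian subscheme containing a nonzero multiple of the projection of $\sigma$ to $\mathcal B^\perp$. Let $e$ be the orthogonal projector onto $\mathcal A'$. For a suitable integer $n\ge1$, the section $\sigma'=ne\sigma$ is defined and $n\sigma-\sigma'$ lies in $\mathcal B$.

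Since $eU=0$, the Betti coordinates of $\sigma'$ are constant on a branch of $Z$. By Manin's theorem of the kernel, a nonzero multiple of $\sigma'$ is a constant section of the fixed part of $\mathcal A'$ over the normalization of $Z$. But $\sigma'(y_1)$ lies in no proper algebraic subgroup of $\mathcal A'_{y_1}$. So this fixed part is all of $\mathcal A'$, and the modular map of $(\mathcal A',\sigma')$ contracts $Z$.

Let $Y'$ be a smooth dense open subset of the closure of the image of $Y$ under this map. As $Z$ passes through a generic point, $d'=\dim Y'\le d-\dim Z$.

The image of $y$ is generic in $Y'$ over $K_0$. By convention 3, the endomorphism algebra over $Y'_i$ is $eE_ie$. The operator replacing $\Gamma_i$ is a fixed positive multiple of $e\Gamma_ie$. The maps $\kappa_{y_i}$ commute with $e$, so the new rank is
$$\varrho'=\operatorname{rank}(e\Gamma e)=\dim eW\le\varrho-\dim(U\cap W).$$
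We have $r(Y_i')\le d'+\varrho'$, by induction if $d'\ge1$ and trivially if $d'=0$. Together with (5.2) this gives
$$r(Y_i)\le\dim U+r(Y'_i)\le\dim U+d-\dim Z+\varrho-\dim(U\cap W)<d+\varrho.\qquad∎$$

### 5.3. Proof of Theorem C

We may assume $t\le g$, and hence that $t$ is fixed. Suppose the theorem fails, and let $(X_i,x_i,H_i)$ be a counterexample for $c=i$. Put $T_i=h(x_i)$. Then $T_i\to\infty$, and both $h(X_i)$ and $\hat h_{H_i}(x_i)$ are $o(T_i)$. In particular the $X_i$ come from a variety over $K_0$.

Let $S'\to S$ be a finite étale cover over which $\mathcal A$ has a level-3 structure. The normalizations $\tilde X_i$ of $X_i\times_SS'$ come from a $K_0$-scheme $\tilde X$. By Definition 1.1 and convention 3, there is a point $y_i\in\tilde X_i$ above $x_i$ such that $H_i$ extends to an abelian subscheme over the component through $y_i$.

The point $y=(y_i)$ is algebraic over $K_0((x_i))$, the field generated over $K_0$ by the point $(x_i)$. So it is defined over $K_1$. It is not defined over $K_0$, because $h(x_i)=T_i$. Let $Y$ be a smooth dense open subset of its Zariski closure over $K_0$, so that $\dim Y\ge1$.

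The orthogonal projector $e_i$ onto $H_i^\perp$ belongs to $E_i$, and $\hat h(e_ix_i)=\hat h_{H_i}(x_i)$. By (5.1), $\operatorname{tr}(e_i\Gamma_ie_i)\to0$. Since $e_i$ has rank at least $g-t$, it follows that $\varrho\le t$.

By Theorem 5.1, the closure of the image of $Y_i$ in $X_i$ is $t$-anomalous for almost all $i$. It contains $x_i$, has bounded degree, and has height $o(T_i)$. This contradicts the choice of the counterexamples. Theorems C and A follow. ∎

## 6. Arbitrary subgroups of the fibers

For a point $x$, let $H_x$ be the identity component of the smallest algebraic subgroup containing it. Then $\hat h_{H_x}(x)=0$, and $\dim H_x\le t$ if $x\in\Sigma$.

### 6.1. Proof of Theorem B(1)

Let $X_x$ be a component through $x$ of a fiber of the map from $X$ to the moduli space of polarized abelian varieties. It has bounded degree. By Faltings' comparison of heights, $h(X_x)\ll\max\{1,h_{\rm Fal}(\mathcal A_{\pi(x)})\}$. The abelian scheme is isotrivial over $X_x$, so $H_x$ extends along $X_x$. Apply Theorem A to $X_x$. ∎

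### 6.2. Borderline points

We first reduce Theorem B(2) to a universal family. By Noetherian induction it is enough to treat a dense open subset of $X$. After a finite étale cover and an isogeny, $\mathcal A$ maps to the principally polarized universal family with level-3 structure.

Positive dimensional fibers of this map on $X$ are $t$-anomalous. So we may assume that it is generically finite on $X$, and finite étale over a dense open subset of the image. There the two heights are comparable, and anomalous subvarieties lift through any given preimage. Hence we may assume $X\subseteq\mathfrak A_g$.

Call $x\in\Sigma$ *borderline* if there is a positive dimensional $Z\subseteq X_{\mathbb C}$ with $\delta_v(Z)=t$, and a branch of $Z$ through a lift of $x$, whose type $(U,\mathcal T)$ satisfies
$$H_1(H_x,\mathbb R)\subseteq U,\qquad H_1(H_x,\mathbb R)\text{ is }J_\tau\text{-stable for all }\tau\in\mathcal T.\tag{6.1}$$

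**Proposition 6.1.** *Borderline points have bounded height.*

*Proof.* We have $\dim Z^{\rm biZar}-\dim Z=\dim\mathcal T+\delta_v(Z)$. Enlarge $Z$ to a weakly optimal subvariety without increasing this number. We keep $\delta_v\ge t$, because $x\notin X^{\deg}(t)$. So $\mathcal T$ and $\delta_v$ are unchanged, and (6.1) persists.

We may therefore fix one diagram in (F3). Choose a subvariety $Z_1$ of a fiber $\varphi^{-1}(q)$ with $\iota_1(Z_1)=Z$. The point $q$ is algebraic, since $x$ is. Let $g_0$ be the difference of the relative dimensions of $\mathcal A_1$ and $\mathcal A_2$. Then $\dim Z_1=g_0-t$. By (6.1), $Z^{\rm biZar}$ contains $x+H_x$, which contains torsion points. Hence $q$ is torsion in its fiber.

We claim that $h(q)$ is bounded. Otherwise take a sequence with $h(q)\to\infty$. After passing to a subsequence, there is a variety $X_1\subseteq\iota_1^{-1}(X)$ in which every infinite subfamily of the $Z_1$ has dense union. Put $X_2=\overline{\varphi(X_1)}$.

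Far enough along the sequence, $X_1\to X_2$ is flat over a neighborhood of $q$. Moreover Theorem A, with $H=0$, puts $q$ on a $0$-anomalous subvariety $Y_2\subseteq X_2$. Let $Y_1$ be a component of $X_1\cap\varphi^{-1}(Y_2)$ containing $Z_1$. Then
$$\dim Y_1\ge\dim Y_2+g_0-t,\qquad r(Y_1)\le g_0+r(Y_2)<g_0+\dim Y_2,$$
where the first inequality comes from flatness. So $\iota_1(Y_1)$ is a $t$-anomalous subvariety of $X$ through $x$. This contradiction proves the claim.

By weak optimality, $Z$ is a component of $X\cap Z^{\rm biZar}$. It is therefore defined over $\overline{\mathbb Q}$ and has bounded degree and height. By (6.1), $H_1(H_x,\mathbb Q)$ is a Hodge substructure along the whole branch, so $H_x$ extends along $Z$. Theorem A, applied to $Z$, bounds $h(x)$. ∎

### 6.3. Counting

Let $\mathcal F$ be a fundamental set for $\mathbf u$ that is the product of $[0,1]^{2g}$ with a finite union of translates of Siegel's fundamental domain. The restriction $\mathbf u|_{\mathcal F}$ is definable in $\mathbb R_{\rm an,exp}$ [PS].

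**Lemma 6.2.** *There is $\kappa$ with the following property. Let $x=\mathbf u(\beta,\tau)$, with $(\beta,\tau)\in\mathcal F$, have degree at most $D\ge2$ and height at most $T\ge2$. Then there are $f\in M_{2g}(\mathbb Z)$ and $w\in\mathbb Z^{2g}$, with entries bounded by $(DT)^\kappa$, such that*
$$fJ_\tau=J_\tau f,\qquad f\beta=w,\qquad\ker f=H_1(H_x,\mathbb R).$$

*Proof.* Call a quantity *polynomial* if it is at most $(DT)^{O(1)}$. Let $A$ be the fiber through $x$. Both $h_{\rm Fal}(A)$ and $\hat h(x)$ are $O(T)$, and all endomorphisms of $A$ are defined over $\mathbb Q(x)$.

By [MW], $\operatorname{End}(A)$ has a basis $a_1,\dots,a_l$ of polynomial Rosati norm. By [GR1], the order of the torsion subgroup of $A(\mathbb Q(x))$ is polynomial, and so is the reciprocal of the least positive height on that group. By [Ma, Thm. A], the lattice of relations among $a_1x,\dots,a_lx$ then has a basis of polynomial size.

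Thus the annihilator of $x$ has a $\mathbb Z$-basis $(f_j)$ of polynomial norm. The endomorphism $f=\sum f_j^\dagger f_j$ kills $x$, and its kernel has identity component $H_x$.

Masser's matrix lemma gives $\|\operatorname{Im}\tau\|\ll DT$ on Siegel's domain. So the Hodge norm and the standard norm on $\mathbb R^{2g}$ differ by a polynomial factor. Hence $f$ and $w=f\beta$ have polynomial entries. ∎

We use the counting theorem of Habegger–Pila [HP, Cor. 7.2], in the form of [DR, Thm. 9.1].

**(HP)** Let $\mathcal Z\subseteq\mathbb R^a\times\mathbb R^b$ be definable in $\mathbb R_{\rm an,exp}$, and let $\epsilon>0$. There is $C$ with the following property. Suppose that $\Lambda\subseteq\mathcal Z$ consists of points whose first components are rational of height at most $R$, and that its second projection has more than $CR^\epsilon$ elements. Then there is a continuous path $[0,1]\to\mathcal Z$, starting in $\Lambda$ and analytic on $(0,1)$, whose first projection is semialgebraic and whose second projection is nonconstant.

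*Proof of Theorem B(2).* Let $c$ bound the height of the borderline points. Let $N(D,T)$ count the $x\in\Sigma$ of degree at most $D$ with $c<h(x)\le T$. We first show that
$$N(D,T)\ll_\epsilon(DT)^\epsilon.\tag{6.2}$$

For $t'\le t$, consider the definable set of all $((f,w),(\beta,\tau))$ with
$$(\beta,\tau)\in\mathcal F\cap\mathbf u^{-1}(X),\qquad fJ_\tau=J_\tau f,\qquad f\beta=w,\qquad\dim\ker f=t'.$$
Suppose (6.2) fails. Then (HP) gives a path in one of these sets, starting at the data that Lemma 6.2 attaches to one of the counted points $x$.

The Zariski closure $Z$ of the image of this path in $X$ has positive dimension and contains $x$. So $\delta_v(Z)\ge t$, and Lemma 2.1(2) yields
$$t\le\delta_v(Z)\le k\le t'\le t .$$
Equality holds throughout. Thus for $0<s<1$ we have $\ker f(s)\subseteq U$, and $f(s)$ commutes with $J_\tau$ for all $\tau\in\mathcal T$. The rank of $f(s)$ is constant on $[0,1]$, so both statements hold at $s=0$ as well. This says that $x$ is borderline, contrary to $h(x)>c$. So (6.2) holds.

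The set $\Sigma$ is Galois stable over a fixed number field [Ge, §8.1]. If one of its points has degree $D$ and height in $(c,T]$, counting conjugates gives $D\ll(DT)^{1/2}$. Hence $D\ll T$. Applying (6.2) once more finishes the proof. ∎

## 7. Applications

### 7.1. Cases of Ge's conjecture

Any polynomial bound for the Faltings height improves automatically to a constant bound.

**Corollary 7.1.** *For each $\kappa>0$, the points $x\in\Sigma$ with $h_{\rm Fal}(\mathcal A_{\pi(x)})\le\kappa\,[K(x):K]^\kappa$ have bounded height.*

*Proof.* Put $D=[K(x):K]$. Theorem B(1) gives $h(x)\ll D^\kappa$. If $h(x)>c$, then Theorem B(2), applied to the conjugates of $x$, gives $D\ll h(x)^{1/(2\kappa)}$. ∎

**Corollary 7.2.** *Fix an abelian variety $A_0$. Consider the fibers each of whose simple factors has CM or is isogenous to a factor of $A_0$. The points of $\Sigma$ in these fibers have bounded height.*

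*Proof.* Let such a fiber $A$ be defined over a field of degree $D$. Over an extension of bounded degree, $A$ is isogenous to a product $A'$ whose factors either belong to a fixed finite set or are simple with CM by a maximal order.

By Tsimerman [Ts, §§3–4], the discriminants of these orders, and hence the Faltings heights of these factors, are polynomially bounded in $D$. The isogeny theorem [GR2, Thm. 1.4] gives an isogeny $A'\to A$ of degree polynomial in $D$. So $h_{\rm Fal}(A)$ is polynomially bounded in $D$, and Corollary 7.1 applies. ∎

**Corollary 7.3.** *Conjecture 1.2 holds for every $X$ and every $t$ in each of the following cases:*

1. *$\mathcal A$ is isogenous to $\mathcal E^n\times A_0$, where $\mathcal E/S$ is an elliptic scheme and $A_0$ is constant.*
2. *The period image of $S$ lies in a one-dimensional special subvariety of the moduli space.*

*Proof.* In both cases, a fiber with more endomorphisms than the geometric generic fiber is covered by Corollary 7.2. In every other fiber all abelian subvarieties extend along $X$, so Theorem A applies. ∎

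In these cases $\mathcal A_{(\le t)}$ is in general larger than $\mathcal A_{\le t}$, because of the CM fibers.

### 7.2. What remains

By Corollary 7.1, Conjecture 1.2 is equivalent to a bound on $\Sigma$ for the Faltings height that is polynomial in the degree of the point. Such a bound is not proved here.

It is also natural to ask whether Theorem C holds with $h(Y)\le c\,(1+h(X)+\hat h_H(x))$. This would give an analogue for abelian schemes of the theorem of Amoroso, Masser and Zannier [AMZ]. The argument of §5 sees only the largest height scale and does not reach it.

## References

- **[AMZ]** F. Amoroso, D. Masser, U. Zannier, *Bounded height in pencils of finitely generated subgroups*, Duke Math. J. 166 (2017).
- **[BCGT]** F. Barroero, L. Capuano, T. Ge, F. Tropeano, *Degeneracy loci and unlikely intersections in abelian schemes*, arXiv:2610.06518.
- **[DGH]** V. Dimitrov, Z. Gao, P. Habegger, *Uniformity in Mordell–Lang for curves*, Ann. of Math. 194 (2021).
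- **[DR]** C. Daw, J. Ren, *Applications of the hyperbolic Ax–Schanuel conjecture*, Compos. Math. 154 (2018).
- **[Ev]** J.-H. Evertse, *An explicit version of Faltings' product theorem and an improvement of Roth's lemma*, Acta Arith. 73 (1995).
- **[Fa]** G. Faltings, *Diophantine approximation on abelian varieties*, Ann. of Math. 133 (1991).
- **[Fe]** L. Ferrigno, *Unlikely intersections with CM abelian varieties in a family and explicit bounds for canonical heights under endomorphisms*, arXiv:2601.05919.
- **[G1]** Z. Gao, *A special point problem of André–Pink–Zannier in the universal family of abelian varieties*, Ann. Sc. Norm. Super. Pisa 17 (2017).
- **[G2]** Z. Gao, *Mixed Ax–Schanuel for the universal abelian varieties and some applications*, Compos. Math. 156 (2020).
- **[G3]** Z. Gao, *Generic rank of Betti map and unlikely intersections*, Compos. Math. 156 (2020).
- **[Ge]** T. Ge, *Intersecting subvarieties of abelian schemes with group subschemes I*, arXiv:2411.16108.
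- **[GR1]** É. Gaudron, G. Rémond, *Nombre de petits points sur une variété abélienne*, J. Inst. Math. Jussieu (2025).
- **[GR2]** É. Gaudron, G. Rémond, *Polarisations et isogénies*, Duke Math. J. 163 (2014).
- **[H1]** P. Habegger, *Intersecting subvarieties of abelian varieties with algebraic subgroups of complementary dimension*, Invent. Math. 176 (2009).
- **[H2]** P. Habegger, *Effective height upper bounds on algebraic tori*, Panoramas et Synthèses 52 (2017).
- **[HP]** P. Habegger, J. Pila, *O-minimality and certain atypical intersections*, Ann. Sci. Éc. Norm. Supér. 49 (2016).
- **[Ma]** D. Masser, *Linear relations on algebraic groups*, in New Advances in Transcendence Theory, Cambridge, 1988.
- **[Mo]** B. Moonen, *Linearity properties of Shimura varieties I*, J. Algebraic Geom. 7 (1998).
- **[MW]** D. Masser, G. Wüstholz, *Endomorphism estimates for abelian varieties*, Math. Z. 215 (1994).
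- **[OAI]** OpenAI, *The abelian Zilber–Pink conjecture*, preprint, github.com/openai/math, 2026.
- **[PS]** Y. Peterzil, S. Starchenko, *Definability of restricted theta functions and families of abelian varieties*, Duke Math. J. 162 (2013).
- **[Ré]** G. Rémond, *Sur le théorème du produit*, J. Théor. Nombres Bordeaux 13 (2001).
- **[Ts]** J. Tsimerman, *The André–Oort conjecture for $\mathcal A_g$*, Ann. of Math. 187 (2018).
- **[YZ]** X. Yuan, S.-W. Zhang, *Adelic line bundles on quasi-projective varieties*, arXiv:2105.13587.
- **[ZP]** *On the Zilber–Pink conjecture for complex semiabelian varieties*, arXiv:2612.22379.
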